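\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fb}{\overline{\mathbf{F}}_2}
\newcommand{\E}{\mathbf{E}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\OO}{\Omega_{\mathbb{O}}}
\newcommand{\Qb}{\overline{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\two}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Aut}{Aut}

\numberwithin{equation}{section}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
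\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{Splitting the Kervaire--Milnor sequence\\ in the remaining dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Theta_d$ be the group of homotopy $d$-spheres and $\bP_{d+1}$ the subgroup of those which bound parallelisable manifolds. Brumfiel showed that $\bP_{d+1}$ is a direct summand of $\Theta_d$, except possibly when $d=2^k-3$. We remove this exception. The main step is that for $j\geq 7$ the Kervaire class $h_j^2$ supports an Adams differential even in the mod $2$ Moore spectrum, which strengthens the theorem of Hill--Hopkins--Ravenel. The proof uses a height $4$ image-of-$J$ spectrum built from their spectrum $\Omega$, a modified Adams--Novikov spectral sequence for it, and a vanishing result on the Adams--Novikov $2$-line of the Moore spectrum.
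\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
For $d\geq 5$, the oriented smooth structures on the $d$-sphere form a finite abelian group $\Theta_d$ under connected sum. Kervaire--Milnor \cite{KM} placed this group in an extension
\begin{equation}\label{eq:KM}
0\to \bP_{d+1}\to \Theta_d\to \Theta_d/\bP_{d+1}\to 0.
\end{equation}
Here $\bP_{d+1}$ is the cyclic subgroup of spheres which bound parallelisable manifolds, and the quotient has index at most two in the cokernel of the $J$-homomorphism $\pi_d\mathrm{SO}\to\pi_d\Sph$. Now that the Kervaire invariant problem is settled in every dimension \cite{Browder,HHR,LWX}, both ends of (\ref{eq:KM}) are known in terms of Bernoulli numbers and the stable stems. This article concerns the extension itself, which we show is always trivial.

Most dimensions were dealt with by Brumfiel between 1968 and 1970; see Table~\ref{tab:known}. He left open the dimensions $d=2^k-3$, and Milnor's survey \cite{Milnor} records these as the only ones where (\ref{eq:KM}) might fail to split. For $k\leq 7$ the group $\bP_{d+1}$ vanishes, the last case being due to Lin--Wang--Xu. For $k\geq 8$ it has order two by Hill--Hopkins--Ravenel, and is generated by the \emph{Kervaire sphere} $\Sigma_K$. The question is whether $\Sigma_K$ can be the connected sum of some homotopy sphere with itself.

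\begin{table}[h]
\centering
\begin{tabular}{|l|c|l|}\hline
Dimension $d\geq 5$ & $\bP_{d+1}$ & Reference \\ \hline
$d$ even & $0$ & \cite{KM} \\
$d\equiv 3$ mod $4$ & cyclic & \cite{BrI} \\
$d\equiv 1$ mod $8$ & $\Z/2$ & \cite{BrII} \\
$d\equiv 5$ mod $8$, $d\neq 2^k-3$ & $\Z/2$ & \cite{BrIII} \\
$d=5,13,29,61,125$ & $0$ & \cite{Browder,BJM,LWX} \\ \hline
$d=2^k-3\geq 253$ & $\Z/2$ & this article \\ \hline
\end{tabular}
\caption{The splitting of (\ref{eq:KM}), case by case.}
\label{tab:known}
\end{table}

\begin{theoremalph}\label{main:splitting}
Let $d=2^k-3$ with $k\geq 8$. Then $\Sigma_K$ is not divisible by $2$ in $\Theta_d$, and
\[\Theta_d\simeq \Z/2\oplus \pi_d\Sph.\]
Consequently, the sequence (\ref{eq:KM}) splits for every $d\geq 5$.
\end{theoremalph}

Browder \cite{Browder} showed that $\Sigma_K$ is standard in dimension $2^{j+1}-3$ precisely when $h_j^2$ survives the Adams spectral sequence for $\Sph$. A version of his argument with coefficients shows that if $\Sigma_K$ is divisible by $2$, then the image of $h_j^2$ survives in the Moore spectrum $\Sph/2$. Our second theorem rules this out.

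\begin{theoremalph}\label{main:moore}
For $j\geq 7$, the class $h_j^2$ on the bottom cell of $\Sph/2$ supports a nonzero Adams differential.
\end{theoremalph}

The closest earlier result is the theorem of Hill--Hopkins--Ravenel \cite[Th.1.1]{HHR}, which is the same statement for $\Sph$. It leaves open the possibility that the differential disappears modulo $2$. They detect $h_j^2$ in the cohomology of a group $C_8$ of automorphisms of a formal group of height $4$, where it becomes a multiple of $4$, so this detection is lost in characteristic $2$; see Rmk.~\ref{rmk:why}. We repair this by mapping to a spectrum lying between $\Sph$ and their spectrum $\Omega$.

\begin{theoremalph}\label{main:detection}
There are maps of $\E_\infty$-rings $\Sph\to\J^4\to\Omega$ such that
\begin{enumerate}
\item $\pi_n\J^4/2=0$ for $n\equiv -2$ modulo $256$, and
\item for $j\geq 2$, any class in $\pi_{2^{j+1}-2}\Sph/2$ detected by $h_j^2$ has nonzero image in $\J^4/2$.
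\end{enumerate}
\end{theoremalph}

The idea behind Th.~\ref{main:detection} comes from Davies \cite{Davies}, who works at the prime $3$ with the equaliser $\J^2$ of an Adams operation and the identity on $\TMF$. This equaliser has a \emph{modified} Adams--Novikov spectral sequence (ANSS) whose $E_2$-page sees classes which $\TMF$ misses. He determines what it sees in filtration $2$, and deduces both nonvanishing and nonexistence statements in the sphere. We carry out this plan at height $4$. The role of the Adams operation is played by an automorphism of the formal group which inverts $C_8$ by conjugation. We do not realise it as a self-map of $\Omega$. Instead, $\J^4$ is the equaliser of two maps from $\Omega$ to a larger ring, as for the spectrum $\J_0(3)$ of Carrick--Davies \cite{CD}.

Part 1 of Th.~\ref{main:detection} follows from the slice, periodicity, and homotopy fixed point theorems of \cite{HHR}. Most of our work goes into part 2. A class detected by $h_j^2$ has many possible representatives on the Adams--Novikov $2$-line. In \cite{HHR} these are handled using Shimomura's computation of the $2$-line for $\Sph$. The $2$-line for $\Sph/2$ also involves the $3$-line for $\Sph$, so we argue differently, and show without computing it that the ambiguity is invisible at height $4$; see Pr.~\ref{pr:vanishing}.

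These methods have their limits. They identify neither the length nor the target of the differential in Th.~\ref{main:moore}, and they do not single out a splitting of (\ref{eq:KM}); see Q.~\ref{q:explicit}.

\subsection*{Outline}
In \S\ref{sec:vanishing}, which is purely algebraic, we prove the vanishing result just mentioned. In \S\ref{sec:J}, we define $\J^4$, prove part 1 of Th.~\ref{main:detection}, and set up the modified ANSS. In \S\ref{sec:nonvanishing}, we combine these to finish Th.~\ref{main:detection} and deduce Th.~\ref{main:moore}. In \S\ref{sec:geometry}, we pass to manifolds and prove Th.~\ref{main:splitting}.

\subsection*{Notation}
Spectra are localised at $2$ from now on, and $\otimes$ denotes their smash product. For an integer $w\geq 1$, we write $\two{w}$ for the largest power of $2$ dividing $w$. We count $1$ as a power of $2$.

We use Adams' computation \cite{Adams} that the cohomology of the Steenrod algebra is spanned in filtrations $1$ and $2$ by the classes $h_a$ and $h_ah_b$, where $h_a$ has internal degree $2^a$ and $h_a^2\neq0$. The long exact sequence for $\Sph/2$ then gives the following for $j\geq 2$.
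\begin{equation}\label{eq:adams}
\parbox{0.82\textwidth}{In stem $2^{j+1}-2$ and filtration $\leq 2$, the only nonzero class on the Adams $E_2$-page for $\Sph/2$ is $h_j^2$.}
\end{equation}
Our reference for Hopf algebroids and $\BP$ is \cite{Ravenel}.

\section{Vanishing on the Adams--Novikov 2-line at height four}\label{sec:vanishing}
This section shows that, in the degrees of the Kervaire classes, a class on the $2$-line for $\Sph/2$ which vanishes on the additive formal group also vanishes on formal groups of height $4$ over a field.

Let $C^\bullet$ be the cobar construction of the Hopf algebroid $(\BP_\ast/2,\BP_\ast\BP/2)$. It is a cosimplicial $\F_2$-algebra with
\[C^s=\F_2[v_1,v_2,\ldots]\otimes P^{\otimes s},\qquad P=\F_2[t_1,t_2,\ldots],\]
and its cohomology is the $E_2$-page of the ANSS for $\Sph/2$. By \emph{weight} we mean half of the internal degree, so $v_i$ and $t_i$ have weight $2^i-1$. There are cosimplicial ideals
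\[I_4=(v_1,v_2,v_3)\subseteq I=(v_1,v_2,\ldots).\]
On any cosimplicial commutative $\F_2$-algebra, the squaring map $\Fr$ commutes with the differential $d$.

\begin{prop}\label{pr:vanishing}
Let $c\in C^2$ be a cocycle which lies in $I$ and whose weight is a power of $2$. Then $\Fr^2c$ is cohomologous to a cocycle in $I_4$.
\end{prop}

We will filter by powers of $I$, as in the algebraic Novikov spectral sequence \cite[\S4.4]{Ravenel}. Let $Q=\F_2[q_0,q_1,\ldots]$, with $q_i$ of weight $2^i-1$. With $t_0=1$, the formulae
\[\Delta(t_n)=\sum_{i=0}^n t_i\otimes t_{n-i}^{2^i},\qquad \psi(q_n)=\sum_{i=0}^n q_i\otimes t_{n-i}^{2^i}\]
make $P$ a Hopf algebra and $Q$ a $P$-comodule algebra. On points, the additive power series $t=\sum t_iT^{2^i}$ acts on $q=\sum q_iT^{2^i}$ by $q\mapsto q\circ t$.

Set $\Qb=Q/q_0$, and write $Q^N$ and $\Qb^N$ for the parts of polynomial degree $N$. For a $P$-comodule $M$, let $C^\bullet(M)=M\otimes P^{\otimes\bullet}$ be its cobar complex and $H^s(M)_w$ its cohomology in weight $w$. Sending $v_i$ to $q_i$ identifies $I^N/I^{N+1}$ with $C^\bullet(\Qb^N)$.

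We will go back and forth between $Q$ and $\Qb$. The passage from $Q$ to $\Qb$ rests on a torsion bound. Its proof is modelled on Burklund's bound for the torsion on the Adams--Novikov $E_2$-page \cite[\S2]{Burklund}.

\begin{lemma}\label{lm:torsion}
For $w\geq 1$, the group $H^s(Q)_w$ is annihilated by $q_0^{2\two{w}}$.
\end{lemma}

\begin{proof}
Adjoin a primitive variable $e$ of weight $0$ and set $\mu=1+q_0^2e$. The Hopf algebroid $(Q[e],Q[e]\otimes P)$ has cohomology $H^\ast(Q)[e]$. As $\mu$ is primitive, multiplication by $\mu^w$ in each weight $w$ is an endomorphism of this Hopf algebroid. Write $q\mapsto q^\mu$ and $t\mapsto t^\mu$ for its effect on points.

We have $q^\mu=q+q_0^2r$ for an additive series $r$ over $Q[e]$ with no linear term. The equation
\[\theta+\sum_{i\geq 1}q_0^{2^i-2}q_i\,\theta^{2^i}=r\]
can be solved recursively for an additive series $\theta$ over $Q[e]$ with no linear term. Then $\tau_q=T+q_0\theta$ satisfies $q\circ\tau_q=q^\mu$. Moreover $t\circ\tau_{q\circ t}=\tau_q\circ t^\mu$. Indeed, both sides give $(q\circ t)^\mu$ after applying $q$, and in the universal case the linear coefficient $q_0$ is not a zero divisor.

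Hence $\tau$ is a natural isomorphism between our endomorphism and the identity, so the two agree on cohomology. For $z\in H^s(Q)_w$, this says that $((1+q_0^2e)^w-1)z=0$. As $\binom{w}{\two{w}}$ is odd, the coefficient of $e^{\two{w}}$ is $q_0^{2\two{w}}z$.
\end{proof}

\begin{cor}\label{cor:bockstein}
Fix $s,w\geq 1$ and $N\geq 0$, and consider the groups $H^{s-1}(\Qb^k)_w$ for $N<k\leq N+2\two{w}$.
\begin{enumerate}
\item If they all vanish, then $H^s(Q^N)_w=0$.
\item Suppose that they vanish except possibly for one value $k$. Let $x\in C^{s-1}(Q^k)_w$ be a cocycle modulo $q_0^{k-N}$ whose reduction modulo $q_0$ spans $H^{s-1}(\Qb^k)_w$. Then $dx/q_0^{k-N}$ spans $H^s(Q^N)_w$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $a=2\two{w}$ and $M=Q^{N+a}/q_0^aQ^N$. By Lm.~\ref{lm:torsion}, the boundary map $H^{s-1}(M)_w\to H^s(Q^N)_w$ is surjective. Let $M_k\subseteq M$ be the image of $q_0^{N+a-k}Q^k$. Then $M_N=0$, $M_{N+a}=M$, and $M_k/M_{k-1}\simeq\Qb^k$, which gives part 1.

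In part 2, the group $H^{s-1}(M_k)_w$ injects into $H^{s-1}(\Qb^k)_w$ and surjects onto $H^{s-1}(M)_w$. The last group is therefore spanned by $q_0^{N+a-k}x$, whose boundary is $dx/q_0^{k-N}$.
\end{proof}

The passage from $\Qb$ back to $Q$ uses the \emph{doubling map} of cosimplicial rings
\[\Phi\colon C^\bullet(Q)\to C^\bullet(\Qb),\qquad q_i\mapsto q_{i+1},\quad t_i\mapsto t_i^2.\]
In polynomial degree $N$, it takes weight $l$ to weight $N+2l$. Groups of negative or fractional weight are zero.

\begin{lemma}\label{lm:doubling}
The map $\Phi\colon H^s(Q^N)_{(w-N)/2}\to H^s(\Qb^N)_w$ is surjective, unless
\[w=N+2l+(2^{i_1}-1)+\cdots+(2^{i_b}-1)\]
for some $1\leq b\leq s$, some $i_1,\ldots,i_b\geq 1$, and some $l$ with $H^{s-b}(Q^N)_l\neq 0$.
\end{lemma}

\begin{proof}
Let $P'=\F_2[t_1^2,t_2^2,\ldots]$. The quotient $E=P/(t_1^2,t_2^2,\ldots)$ is an exterior algebra on primitive generators, and it coacts trivially on $\Qb$. The Cartan--Eilenberg spectral sequence \cite[A1.3.14]{Ravenel} thus takes the form
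\[\Ext^a_{P'}\big(\F_2,\Qb^N\otimes\Ext^b_E(\F_2,\F_2)\big)\Longrightarrow H^{a+b}(\Qb^N).\]
The map $\Phi$ identifies $(P,Q)$ with $(P',\Qb)$, and the map in the statement is the edge map. The ring $\Ext_E(\F_2,\F_2)$ is polynomial on classes of degree $1$ and weights $2^i-1$ for $i\geq1$. Filtering it by weight gives trivial $P'$-comodules, so the term with $a=s-b$ vanishes in weight $w$ unless $w$ has the stated form.
\end{proof}

Let us record what this says in low degrees. As $q_0$ acts injectively on $Q$, Lms.~\ref{lm:torsion} and \ref{lm:doubling} show that $H^0(Q^N)$ is spanned by $q_0^N$ in weight $0$, and that $H^0(\Qb^N)$ is spanned by $q_1^N$ in weight $N$. By Cor.~\ref{cor:bockstein},
\begin{equation}\label{eq:H1}
H^1(Q^N)_l\neq 0\quad\Longrightarrow\quad N<l\leq N+2\two{l}.
\end{equation}
If such an $l$ is not a power of $2$, then $\two{l}\leq l/3$ and hence $l\leq 3N$.

One family of classes in degree $2$ will escape our estimates, so we construct it by hand.

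\begin{mydef}\label{df:xi}
Let $x=q_1^6+q_0^2q_1^3q_2\in Q^6$, of weight $6$. Both summands have coboundary $q_0^2q_1^4\otimes t_1^2$ modulo $q_0^3$, so there is a cocycle
\[y=dx/q_0^3\in C^1(Q^3)_6.\]
Let $\tilde y\in C^1(Q^3)_{15}$ be the lift of the cocycle $\Phi y$ which does not involve $q_0$. Define cocycles
\[z=d\tilde y/q_0\in C^2(Q^2)_{15},\qquad \xi=\Phi z\in C^2(\Qb^2)_{32}.\]
\end{mydef}

Among the $q_i$, the cochains $x$ and $y$ involve only $q_0,q_1,q_2$ and are at most linear in $q_2$. So $\tilde y$ and $z$ involve only $q_0,\ldots,q_3$ and are at most linear in $q_3$. As $z$ has polynomial degree $2$, it lies in $(q_0,q_1,q_2)$, and therefore
\begin{equation}\label{eq:xi}
\xi\in(q_1,q_2,q_3).
\end{equation}

\begin{lemma}\label{lm:E1}
Let $w$ be a power of $2$, and let $N\geq 3$ satisfy $15N<w$. Then $H^2(\Qb^N)_w=0$ unless $w=16N$. In that case $N=2^{r+1}$ for some $r$, and this group is spanned by $\Fr^r\xi$.
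\end{lemma}

\begin{proof}
We will repeatedly use the following remark.
\begin{itemize}
\item[($\ast$)] A positive number of the form $w-2^a$ is at least $w/2$, and a positive number of the form $w-2^a-2^{a'}$ is at least $w/4$.
\end{itemize}

First we check that the exceptions of Lm.~\ref{lm:doubling} do not occur for $s=2$. If $b=2$, then $l=0$ and $N-2=w-2^{i_1}-2^{i_2}$, which contradicts ($\ast$). If $b=1$ and $l$ is a power of $2$, then $N-1=w-2l-2^{i_1}$, which also contradicts ($\ast$). If $b=1$ and $l$ is not a power of $2$, then $l\leq 3N$ by (\ref{eq:H1}). This gives $0<w-2^{i_1}<7N<w/2$, again a contradiction.

So we may assume that $N$ is even and that $H^2(\Qb^N)_w$ is the image under $\Phi$ of $H^2(Q^N)_m$, where $m=(w-N)/2$. Note that $2\two{m}=\two{N}$. In order to apply Cor.~\ref{cor:bockstein}, let
\[N<k\leq N+\two{N}\leq 2N\]
and consider $H^1(\Qb^k)_m$. The exception in Lm.~\ref{lm:doubling} would be $m=k+2^i-1$. This gives $w-2^{i+1}=N+2k-2<5N$, against ($\ast$). Hence $H^1(\Qb^k)_m$ is the image under $\Phi$ of $H^1(Q^k)_l$, where $m=k+2l$. If it is nonzero, then by (\ref{eq:H1})
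\begin{equation}\label{eq:constraints}
w=N+2k+4l,\qquad k<l\leq k+2\two{l}.
\end{equation}
As $0<w-4l\leq 5N$, we see from ($\ast$) that $l$ is not a power of $2$, so $l\leq 3k$.

Suppose that $N$ is not a power of $2$, so that $k\leq 4N/3$. Then $4l>14N-2k>8k$, that is, $k<l/2$. Now (\ref{eq:constraints}) gives $l<4\two{l}$, so $l=3u$ with $u=\two{l}$. Since $N+2k<3k<5u$, we have $12u<w<17u$. This forces $w=16u$ and $N+2k=4u$. But then $w=4(N+2k)\leq 44N/3<15N$, a contradiction.

Suppose that $N$ is a power of $2$. As $15N<w\leq N+14k\leq 29N$, we have $w=16N$. Thus $4l=15N-2k$, and so $11N/4\leq l<13N/4$. Moreover $2\two{l}\geq l-k\geq 3N/4$, so $l$ is a multiple of $N/2$. The only possibility is $l=3N$ and $k=3N/2$.

Part 1 of Cor.~\ref{cor:bockstein} now gives the vanishing for $w\neq 16N$. Let $w=16N$ and $N=2^{r+1}$, and take $l=3N$ and $k=3N/2$. The element $\Fr^rx$ reduces to $q_1^l$ modulo $q_0$, and its coboundary is $q_0^{l-k}\Fr^ry$. By part 2 of Cor.~\ref{cor:bockstein}, the class $\Fr^ry$ spans $H^1(Q^k)_l$, so $\Phi\Fr^ry$ spans $H^1(\Qb^k)_m$. The latter cocycle lifts to $\Fr^r\tilde y$, whose coboundary is $q_0^{k-N}\Fr^rz$. By part 2 once more, $\Fr^rz$ spans $H^2(Q^N)_m$. Applying $\Phi$ finishes the proof.
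\end{proof}

\begin{proof}[Proof of Pr.~\ref{pr:vanishing}]
Let $w$ be the weight of $\Fr^2c$, and let $L$ be the least integer with $15L>w$. As $v_i$ has weight at least $15$ for $i\geq 4$, every cochain of weight $w$ in $I^L$ lies in $I_4$. We have $\Fr^2c\in I^4$, so we may assume that $L>4$. It suffices to find, for each $4\leq N\leq L$, a decomposition in weight $w$
\[\Fr^2c=c_N+e_N+db_N,\qquad c_N\in I^N,\quad e_N\in I_4,\quad de_N\in I^L.\]
Start with $c_4=\Fr^2c$. Suppose that we have such a decomposition for some $N<L$, and note that $15N<w$. As $dc_N=de_N\in I^{N+1}$, the leading term of $c_N$ defines a class in $H^2(\Qb^N)_w$. If this class is zero, then changing $c_N$ by a coboundary moves it into $I^{N+1}$, which completes the step.

Otherwise, Lm.~\ref{lm:E1} says that $w=16N$ and that this class is $\Fr^r\xi$, where $N=2^{r+1}$. Replacing each $q_i$ in $\xi$ by $v_i$ gives a cochain $\tilde\xi\in I^2$ with $d\tilde\xi\in I^3$, and $\tilde\xi\in I_4$ by (\ref{eq:xi}). Then $\Fr^r\tilde\xi$ lies in $I_4\cap I^N$ and has leading term $\Fr^r\xi$. Its coboundary lies in $I^{3N/2}$, which is contained in $I^L$ as $15\cdot 3N/2>w$. Adding $\Fr^r\tilde\xi$ to both $c_N$ and $e_N$ returns us to the previous case.
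\end{proof}

\section{The modified Adams--Novikov spectral sequence for \texorpdfstring{$\J^4$}{J4}}\label{sec:J}
In this section, we define $\J^4$, show that it inherits a gap from $\Omega$, and compare its modified ANSS with the cohomology of a mapping torus.

Let $G=C_8$, with generator $\gamma$ and real regular representation $\rho$. Write $\MU^{((G))}$ for the norm from $C_2$ to $G$ of Real bordism; its underlying spectrum is $\MU^{\otimes 4}$. Hill--Hopkins--Ravenel invert a class $D$ of degree $19\rho$ to obtain commutative rings
\[\OO=D^{-1}\MU^{((G))},\qquad \Omega=\OO^{hG}.\]
We use the following four results of theirs.
\begin{enumerate}
\item[(H1)] The spectra $\MU^{((C_{2^k}))}$ are pure and isotropic. If a $G$-spectrum $Y$ is a sequential colimit of spectra $S^{-m\rho}\otimes T$ with $T$ pure and isotropic, then $\pi_i^GY=0$ for $i=-1,-2,-3$ \cite[Th.6.1 \& \S8]{HHR}.
\item[(H2)] The geometric fixed points of $\OO$ vanish at all nontrivial subgroups, so $Y^G\simeq Y^{hG}$ for every $\OO$-module $Y$ \cite[\S10]{HHR}.
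\item[(H3)] There is a unit in $\pi_{256}\Omega$ \cite[Th.9.19]{HHR}.
\item[(H4)] Let $A=\Z_2[\zeta_8]$. There is an equivariant ring map $\pi_\ast\OO\to A[u^{\pm1}]$ from the underlying homotopy groups, classifying a Lubin--Tate formal $A$-module. Here $\gamma$ acts $A$-linearly and multiplies $u$ by a primitive eighth root of unity \cite[\S11]{HHR}.
\end{enumerate}

Let $\alpha\colon G\to G$ be inversion, and write $\alpha^\ast Y$ for a $G$-spectrum $Y$ with its action twisted by $\alpha$.

\begin{mydef}
Set $X_0=\OO$ and $X_1=\OO\otimes\alpha^\ast\OO$. The inclusions of the two factors are equivariant maps $\eta_L\colon X_0\to X_1$ and $\eta_R\colon X_0\to\alpha^\ast X_1$. Using the canonical equivalence $(\alpha^\ast X_1)^{hG}\simeq X_1^{hG}$, they induce two maps of $\E_\infty$-rings $\Omega\to X_1^{hG}$. We define $\J^4$ to be their equaliser.
\end{mydef}

\begin{prop}\label{pr:gap}
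The group $\pi_n\J^4$ vanishes for $n\equiv -2,-3$ modulo $256$. In particular, $\pi_n\J^4/2=0$ for $n\equiv-2$ modulo $256$.
\end{prop}

\begin{proof}
As $\alpha$ restricts to the identity of $C_2$, we have $\alpha^\ast\MU^{((G))}\simeq\MU^{((G))}$. Also $\alpha^\ast\rho\simeq\rho$. Hence $X_1$ is a sequential colimit of spectra
\[S^{-m\rho}\otimes\MU^{((G))}\otimes\MU^{((G))}.\]
The spectrum $\MU^{((G))}\otimes\MU^{((G))}$ is the restriction of $\MU^{((C_{16}))}$ to $G$. Slices commute with restriction, and isotropic slice cells restrict to sums of isotropic slice cells, so it is pure and isotropic.

By (H1) and (H2), both $\Omega$ and $X_1^{hG}$ have no homotopy in degrees $-1$, $-2$, and $-3$. Both are $\Omega$-modules, so by (H3) the same holds in all degrees congruent to these modulo $256$. Now use the exact sequence $\pi_{n+1}X_1^{hG}\to\pi_n\J^4\to\pi_n\Omega$.
\end{proof}

It is convenient to write $\J^4$ as a single limit. Let $\cI$ be the Grothendieck construction on the pair of functors $\mathrm{id},\alpha\colon BG\to BG$. This category has objects $0$ and $1$, each with automorphism group $G$, and the morphisms $0\to 1$ are $g\eta_L$ and $g\eta_R$ for $g\in G$, with
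\[\eta_Lg=g\eta_L,\qquad \eta_Rg=g^{-1}\eta_R.\]
The rings $X_0$ and $X_1$ form an $\cI$-diagram $X$ with limit $\J^4$. The space $|\cI|$ is the mapping torus of $\alpha$ acting on $BG$, so its fundamental group is $C_8\rtimes\Z$, with $\Z$ acting by inversion.

Next, we map this diagram to a field. Give $X_0$ the complex orientation $x$ coming from the first factor of $\MU^{\otimes4}$. Reducing (H4) modulo the maximal ideal of $A$ and setting $u=1$ gives a $G$-invariant ring map
\[\lambda_0\colon\pi_\ast X_0\to\Fb\]
which classifies a formal group law $F$ of height $4$. Expressing $\gamma x$ as a power series in $x$ and applying $\lambda_0$ gives a strict automorphism $\zeta$ of $F$. As $\gamma^4$ acts by complex conjugation, $\zeta^4=[-1]_F$.

\begin{lemma}\label{lm:sigma}
The coefficient of $T^2$ in $\zeta(T)$ is nonzero, and there is a strict automorphism $\sigma$ of $F$ with $\sigma\zeta\sigma^{-1}=\zeta^{-1}$.
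\end{lemma}

\begin{proof}
The endomorphism ring of $F$ is the maximal order in a central division algebra over $\mathbf{Q}_2$ \cite[\S A2.2]{Ravenel}. In this ring $(\zeta-1)^4$ is a unit multiple of $2$. As $F$ has height $4$, the endomorphism $\zeta-1$ has height $1$, so it is a uniformiser with leading term $a_0T^2$ for some $a_0\neq0$. Thus $\zeta(T)=T+a_0T^2+\cdots$.

By the Skolem--Noether theorem, some element $\sigma$ of the division algebra conjugates $\zeta$ to $\zeta^{-1}$. After multiplying by a power of $\zeta-1$, we may assume that $\sigma$ is an automorphism of $F$. If $\sigma_0$ is its linear coefficient, then the coefficients of $T^2$ in $\sigma\zeta\sigma^{-1}$ and $\zeta^{-1}$ are $a_0/\sigma_0$ and $a_0$. Hence $\sigma_0=1$.
\end{proof}

\begin{lemma}\label{lm:point}
The map $\lambda_0$ extends to a map $\lambda$ from the $\cI$-diagram of rings $\pi_\ast X$ to the constant diagram $\Fb$.
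\end{lemma}

\begin{proof}
The ring $\pi_\ast X_0$ is flat over $\MU_\ast$. A ring map out of $\pi_\ast X_1$ therefore consists of two ring maps out of $\pi_\ast X_0$ and a strict isomorphism between the resulting formal group laws. The universal isomorphism is the series $\beta$ with $\eta_Rx=\beta(\eta_Lx)$. Let $\lambda_1$ correspond to $(\lambda_0,\lambda_0,\sigma)$, so that $\lambda_1\eta_L=\lambda_1\eta_R=\lambda_0$.

The generator of $G$ acts on $X_1$ as $\gamma\otimes\gamma^{-1}$. Applying it to the equation defining $\beta$ shows that $\lambda_1\gamma$ corresponds to $(\lambda_0,\lambda_0,\zeta^{-1}\sigma\zeta^{-1})$. By Lm.~\ref{lm:sigma}, this is $\lambda_1$.
\end{proof}

Orient $X_1$ by $\eta_Lx$. Through $\lambda$, each morphism of $\cI$ now determines a strict automorphism of $F$, compatibly with composition: $\gamma$, $\eta_L$, and $\eta_R$ give $\zeta$, the identity, and $\sigma$. Replace $F$ by a strictly isomorphic $2$-typical law, which does not change the coefficient of $T^2$ in any strict automorphism. An element of $C^s$ is a function of a $2$-typical law in characteristic $2$ and $s$ composable strict isomorphisms. Evaluation therefore gives a map of cosimplicial rings
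\[\ev\colon C^\bullet\to C^\bullet(\cI;\Fb)\]
to the cochains on the nerve of $\cI$. As $F$ has height $4$, this map kills $I_4$.

The construction below is that of \cite[\S11]{HHR}, with $\cI$ in place of a finite group. We call the result the \emph{modified ANSS}, following \cite{Davies}.

\begin{prop}\label{pr:manss}
The Bousfield--Kan spectral sequence
\[E_2^{s,t}={\lim_{\cI}}^s\,\pi_tX/2\Longrightarrow\pi_{t-s}\J^4/2\]
vanishes for odd $t$. It receives a map from the ANSS for $\Sph/2$, compatible with the unit of $\J^4$, such that the composite
\[H^s(C^\bullet)\to{\lim_{\cI}}^s\,\pi_\ast X/2\xrightarrow{\lambda}H^s(\cI;\Fb)\]
is induced by $\ev$.
\end{prop}

\begin{proof}
The homotopy groups of $X_0$ and $X_1$ are even and torsion free, which gives the first claim. Let $Z^\bullet$ be the cosimplicial replacement of $X$, so each $Z^m$ is a finite product of copies of $X_0$ and $X_1$. Consider the maps of cosimplicial rings
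\[\MU^{\otimes\bullet+1}\to\MU^{\otimes\bullet+1}\otimes Z^\bullet\leftarrow Z^\bullet\]
and tensor them with $\Sph/2$. As $Z^m$ is complex orientable, $\pi_\ast(\MU^{\otimes\bullet+1}\otimes Z^m/2)$ is a resolution of $\pi_\ast Z^m/2$ for each $m$. By the Eilenberg--Zilber theorem, the right-hand map is an isomorphism on $E_2$-pages, and it is an equivalence on totalisations. The left-hand map is then the desired map of spectral sequences.

Let $\mathcal{M}$ be the stack of formal group laws and strict isomorphisms in characteristic $2$, which is presented by either $\MU$ or $\BP$. For fixed $m$, the resolution above is the pullback of the \v{C}ech complex of $\Spec\MU_\ast/2\to\mathcal{M}$. So on $E_2$-pages, our map is pullback along the map $\Spec\pi_\ast Z^\bullet/2\to\mathcal{M}$ classifying the formal groups of the $Z^m$. Composing with $\lambda$ gives pullback along
\[|\cI|\times\Spec\Fb\to B\Aut(F)\times\Spec\Fb\to\mathcal{M},\]
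where $\Aut(F)$ is the discrete group of strict automorphisms. On cobar cochains, this is $\ev$.
\end{proof}

\section{Nonvanishing of Kervaire classes modulo 2}\label{sec:nonvanishing}
We can now put the last two sections together. As $t_1$ is primitive, for each $j\geq1$ there is a cocycle of weight $2^j$
\[\kappa_j=t_1^{2^{j-1}}\otimes t_1^{2^{j-1}}\in C^2.\]
The Hopf algebra $P$ is the dual Steenrod algebra graded by weight, so by Adams' computation the reduction of $\kappa_j$ spans $H^2(C^\bullet/I)$ in weight $2^j$.

\begin{lemma}\label{lm:square}
The class $\ev(\kappa_j)\in H^2(\cI;\Fb)$ is nonzero.
\end{lemma}

\begin{proof}
The group $H_1(\cI;\Z)$ is the abelianisation $\Z/2\oplus\Z$ of $C_8\rtimes\Z$, with $\gamma$ generating the first summand. Let $a,b\in H^1(\cI;\F_2)$ be dual to the two generators. The square of a class of degree $1$ is its Bockstein. As $b$ lifts to $\Z/4$ and $a$ does not, we have $b^2=0$ and $a^2\neq 0$.

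The function $t_1$ sends a strict automorphism to its coefficient of $T^2$. By Lm.~\ref{lm:sigma}, $\ev(t_1)=a_0a+b_0b$ for some $a_0,b_0\in\Fb$ with $a_0\neq0$. Therefore
\[\ev(\kappa_j)=\big(a_0^{2^{j-1}}a+b_0^{2^{j-1}}b\big)^2=a_0^{2^j}a^2\neq0.\qedhere\]
\end{proof}

\begin{remark}\label{rmk:why}
The restriction of $a$ to $C_8$ does lift to $\Z/4$, so $\ev(\kappa_j)$ restricts to zero in $H^2(C_8;\Fb)$. This is the reason for passing from $\Omega$ to $\J^4$.
\end{remark}

\begin{prop}\label{pr:algdetection}
Let $c\in C^2$ be a cocycle of weight $2^j$ which is nonzero in $H^2(C^\bullet/I)$. Then $\ev(c)$ is nonzero in $H^2(\cI;\Fb)$.
\end{prop}

\begin{proof}
After changing $c$ by a coboundary, $c-\kappa_j$ lies in $I$. By Pr.~\ref{pr:vanishing}, the cocycle $\Fr^2c-\kappa_{j+2}$ is cohomologous to one in $I_4$, on which $\ev$ vanishes. So in cohomology $\Fr^2\ev(c)=\ev(\kappa_{j+2})$, which is nonzero by Lm.~\ref{lm:square}.
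\end{proof}

As in \cite[\S1.3]{HHR} and \cite[\S4]{Davies}, the last step is that a class of such low filtration cannot be hit by a differential.

\begin{proof}[Proof of Th.~\ref{main:detection}]
Part 1 is Pr.~\ref{pr:gap}. For part 2, let $n=2^{j+1}-2$ and let $f\in\pi_n\Sph/2$ be detected by $h_j^2$.

The $0$-line of the ANSS for $\Sph/2$ is $\F_2[v_1]$, which injects into $\pi_\ast\mathrm{KU}/2$. The image of $f$ in the latter factors through $\pi_n\mathrm{KO}/2$, which vanishes as $n\equiv 6$ modulo $8$. The $1$-line vanishes in even stems. Hence $f$ has Adams--Novikov filtration at least $2$, and determines a class represented by a cocycle $c\in C^2$ of weight $2^j$.

The Thom map from the ANSS to the Adams spectral sequence sends $c$ to $h_j^2$, and it factors through reduction modulo $I$. So Pr.~\ref{pr:algdetection} applies to $c$. By Pr.~\ref{pr:manss}, the image of $c$ in $E_2^{2,n+2}$ of the modified ANSS is a nonzero permanent cycle, which represents the image of $f$. The only possible source of a differential hitting it is $E_2^{0,n+1}$, and this group is zero as $n+1$ is odd.
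\end{proof}

\begin{proof}[Proof of Th.~\ref{main:moore}]
By (\ref{eq:adams}) the class $h_j^2$ is nonzero, and it is not hit, as the Adams $0$-line for $\Sph/2$ vanishes in positive stems. If it were a permanent cycle, it would detect a class in $\pi_{2^{j+1}-2}\Sph/2$. For $j\geq7$ this degree is congruent to $-2$ modulo $256$, so no such class exists by the two parts of Th.~\ref{main:detection}.
\end{proof}

\section{Indivisibility of the Kervaire sphere}\label{sec:geometry}
It remains to turn half of a Kervaire sphere into a class detected by $h_j^2$. We follow Browder's method \cite{Browder} in the form given to it by Brown \cite{Brown}, using oriented manifolds and coefficients in $\Z/2$. Throughout, $j\geq 7$, $m=2^j-1$, $n=2m$, and $K=K(\F_2,m)$.

Let $B$ be the fibre of the Wu class $\BSO\to K(\F_2,m+1)$, the class corresponding to $\chi(\mathrm{Sq}^{m+1})U$ under the Thom isomorphism. Write $MB$ for its Thom spectrum. We need two facts about $MB$. The first is that it cannot see classes of Adams filtration $3$ in degree $n$.

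\begin{lemma}\label{lm:wu}
If $f\in\pi_n\Sph/2$ has Adams filtration at least $3$, then its image in $\pi_nMB/2$ is zero.
\end{lemma}

\begin{proof}
Let $R_1$ be the fibre of $MB\to\MSO$. As $B\to\BSO$ has fibre $K$, the spectrum $R_1$ is the colimit of a local system on $\BSO$ with value $\Sigma^\infty K$. In degrees $\leq n$, the only nonzero homotopy groups of $\Sigma^\infty K$ are copies of $\Z/2$ in degrees $m$ and $n$; see \cite[\S1]{Brown}. Truncating this local system gives a fibre sequence
\[R_2\to R_1\to\Sigma^mH\F_2\otimes\Sigma^\infty_+\BSO,\]
in which $R_2$ is $n$-connective and $\pi_nR_2$ is killed by $2$. In particular, $\tau_{\leq n}R_2$ is an $H\F_2$-module. The $2$-local spectrum $\MSO$ is a sum of Eilenberg--Mac~Lane spectra \cite{Wall}, so its unit factors through $\tau_{\leq0}\Sph$. Hence $\tau_{\geq1}\Sph\to MB$ lifts to $R_1$.

By duality, regard $f$ as a map $Y=S^{n-1}\cup_2e^n\to\Sph$. Let $\overline{H}$ be the fibre of $\Sph\to H\F_2$. Then $f$ lifts uniquely to $\tau_{\geq1}\Sph$ and to $\overline{H}$, and the lift to $\overline{H}$ has filtration at least $2$. The sequence $\tau_{\geq1}\Sph\to\overline{H}\to H\Z_{(2)}$ is short exact on mod $2$ homology, so its first map is an isomorphism of Adams $E_2$-pages in positive stems. Classes of filtration $\leq1$ cannot be hit by differentials, so the lift to $\tau_{\geq1}\Sph$ also has filtration at least $2$. It is therefore a composite $Y\to Y'\to\tau_{\geq1}\Sph$ of two maps which are zero on mod $2$ homology.

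Such a map becomes null when followed by any map to an $H\F_2$-module. Thus $Y'\to R_1$ lifts to $R_2$, and then $Y\to R_2$ lifts to $\tau_{>n}R_2$. As $Y$ has dimension $n$, this last map is null.
\end{proof}

The second fact is that $B$-manifolds have a Kervaire invariant. By \cite[\S1]{Brown}, the map $\Z/2\simeq\pi_n\Sigma^\infty K\to\pi_n(MB\otimes \Sigma^\infty K)$ is injective, and one can choose a homomorphism $h\colon\pi_n(MB\otimes \Sigma^\infty K)\to\Z/4$ which is nonzero on its image. A closed $n$-dimensional $B$-manifold $M$ and a class $x\in H^m(M;\F_2)$ give a reduced bordism class $[M,x]$, and the function $\varphi(x)=h[M,x]$ satisfies
\[\varphi(x+y)=\varphi(x)+\varphi(y)+2\,(xy)[M].\]
As $M$ is oriented and $m$ is odd, $x^2=\mathrm{Sq}^1\mathrm{Sq}^{m-1}x=0$. So $\varphi$ takes values in $2\Z/4\simeq\F_2$, and is a quadratic refinement of the intersection form. Its Arf invariant vanishes if $M$ bounds a $B$-manifold, since $\varphi$ then vanishes on a Lagrangian.

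If $x$ is supported in the interior of a codimension zero submanifold, then $[M,x]$ depends only on that submanifold with its $B$-structure. If this structure comes from a framing, then $[M,x]$ comes from $\pi_n\Sigma^\infty K$, and $\varphi$ is the usual Kervaire form on such classes \cite{Browder,Brown}.

Finally, recall that $\pi_nMB/2$ is the bordism group of compact $B$-manifolds $W$ with an identification $\partial W=\Sigma\sqcup\Sigma$ for some closed $B$-manifold $\Sigma$. Such a $W$ represents zero precisely when there is a $B$-manifold $V$ with $\partial V=\Sigma$ for which $W\cup(-V)\cup(-V)$ bounds. Likewise, framed manifolds of this shape give classes in $\pi_n\Sph/2$.

\begin{prop}\label{pr:browder}
If $\Sigma_K$ is divisible by $2$ in $\Theta_{n-1}$, then some class in $\pi_n\Sph/2$ is detected by $h_j^2$.
\end{prop}

\begin{proof}
Suppose that $\Sigma_K$ is oriented diffeomorphic to $\Sigma\#\Sigma$. Let $W_0$ be the Kervaire plumbing, a framed manifold with boundary $\Sigma_K$ whose Kervaire form has Arf invariant one. Attach an $(n-1)$-handle along the neck of the connected sum to obtain $W$ with $\partial W=\Sigma\sqcup\Sigma$. As $n\equiv6$ modulo $8$, both $\pi_{n-2}\mathrm{SO}$ and $\pi_{n-1}\mathrm{SO}$ vanish. So the stable framing extends over $W$, and the two induced framings of $\Sigma$ are homotopic. Hence $W$ defines a class $f\in\pi_n\Sph/2$.

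We claim that $f$ is nonzero in $\pi_nMB/2$. Let $V$ be any $B$-manifold with $\partial V=\Sigma$, and set $M=W\cup(-V)\cup(-V)$. As the pieces of $M$ meet along homotopy spheres, there is an orthogonal decomposition in mod $2$ cohomology
\[H^m(M)\simeq H^m(W_0,\partial W_0)\oplus H^m(V,\partial V)\oplus H^m(V,\partial V).\]
The form $\varphi$ has Arf invariant one on the first summand, and its restrictions to the other two summands are isomorphic. So $M$ has Arf invariant one and does not bound, which proves the claim.

By Lm.~\ref{lm:wu}, the class $f$ has Adams filtration at most $2$. By (\ref{eq:adams}), it is detected by $h_j^2$.
\end{proof}

\begin{proof}[Proof of Th.~\ref{main:splitting}]
Let $d=2^k-3$ with $k\geq8$. By Pr.~\ref{pr:browder} and Th.~\ref{main:moore} with $j=k-1$, the sphere $\Sigma_K$ is nonzero in the vector space $\Theta_d/2$. Any linear functional which is nonzero on it gives a retraction of $\Theta_d$ onto $\bP_{d+1}\simeq\Z/2$. As $d\equiv5$ modulo $8$, the image of $J$ is zero and $\Theta_d/\bP_{d+1}$ is the whole integral $d$-stem \cite{KM}. All other dimensions are covered by Table~\ref{tab:known}.
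\end{proof}

\begin{question}\label{q:explicit}
For $d=2^k-3\geq253$, is there a geometrically defined invariant $\Theta_d\to\Z/2$ which is additive and takes the value one on $\Sigma_K$?
\end{question}

\end{document}
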